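\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\Un}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bG}{\partial G}
\newcommand{\oG}{\overline G}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\CRed}{C^*_{\rm red}}
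\newcommand{\Met}{\operatorname{Met}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \textbf{Step #1.}}

\begin{document}

\title[Complementary series]{Complementary series of hyperbolic groups and associated $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a non-elementary hyperbolic group with a strongly hyperbolic invariant metric $d$. The quasi-regular representation of $G$ on its boundary has a natural deformation $\pi_{d,s}$, $0<s<1/2$, which is unitary provided a certain Riesz operator is positive. We prove that this operator is always positive for small $s$. So $G$ has a complementary series, even if it has Kazhdan's property (T). Next, we show that every unitary $\pi_{d,s}$ has a spectral gap, and deduce that the $C^*$-algebra it generates contains the compact operators. For small $s$, these form its only non-trivial ideal. The weak equivalence class of $\pi_{d,s}$ determines $s$ and, up to a bounded error, the metric $d$. As an application, the spectrum in $C^*(G)$ of a symmetric finitely supported generating probability measure contains an interval starting at its spectral radius.
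\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a non-elementary hyperbolic group and $R$ its largest finite normal subgroup. A hyperbolic invariant metric $d$ on $G$, quasi-isometric to a word metric, determines a Patterson--Sullivan measure $\nu$ on the boundary $\bG$, and hence a quasi-regular representation $\pi_{d,0}$ on $L^2(\bG,\nu)$. By work of Bader and Muchnik \cite{BM} and of Garncarek \cite{Gar}, $\pi_{d,0}$ is irreducible, and its unitary equivalence class determines $d$ up to scaling and a bounded error. None of this is visible in the space $\Prim(G)$ of weak equivalence classes of irreducible representations: every $\pi_{d,0}$ is weakly equivalent to the regular representation of $G/R$ (see \cite[\S1.2]{CKM}).

For a uniform lattice in a simple Lie group of rank one, $\pi_{d,0}$ is one end of a curve of non-tempered representations, the complementary series. The formulas which define this curve make sense for every $G$. Let $\Met(G)$ be the set of \textbf{strongly hyperbolic} metrics on $G$ with growth rate one (see Definition~\ref{Def-Met}). Up to scaling, it contains the orbit metrics of geometric actions on CAT($-1$) spaces and the Green metrics of finitely supported symmetric random walks; in particular, it is never empty. For $d\in\Met(G)$ and $0<s<1/2$, set
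$$
\sigma_s(g)f(x)=\Big(\frac{dg_*\nu}{d\nu}(x)\Big)^{\frac12+s}f(g^{-1}x),
\qquad
I_sf(x)=\int_{\bG}e^{(1-2s)(x|y)}f(y)\,d\nu(y),
$$
where $(x|y)$ is the Gromov product. The hermitian form $\langle I_sf,f'\rangle$ is invariant under $\sigma_s$. We call the pair $(d,s)$ \textbf{unitary} if the \textbf{Riesz operator} $I_s$ is a positive operator on $L^2(\bG,\nu)$. In this case, completion gives a unitary representation $(\pi_{d,s},\HH_{d,s})$ of $G$. These representations form the \textbf{complementary series}.

Two questions arise. Does every hyperbolic group have a complementary series? If so, which of its members define the same point of $\Prim(G)$?

The first question has a classical answer for symmetric spaces of rank one \cite{Kos} and for regular trees \cite{FP}. Positivity also holds when $d$ is conditionally of negative type (see \cite{Bou}, \cite{BP}), but this excludes all groups with property (T). For a general hyperbolic group, Boyer and Picaud \cite{BP} introduced $I_s$ and proved that $\pi_{d,s}$ is irreducible, \textit{assuming} that $I_s$ is positive. Without this assumption, Boucher and \v Spakula \cite{BSp} obtained uniformly bounded representations on Sobolev spaces over $\bG$. To our knowledge, the positivity problem has remained open. Our first result solves it.

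\begin{thmx}\label{ThmA}
Let $G$ be a non-elementary hyperbolic group and $d\in\Met(G)$. There exists $s_0>0$ such that $I_s$ is positive and injective for $0<s<s_0$. For these $s$, the unitary representation $\pi_{d,s}$ has a function of positive type which is comparable to $g\mapsto e^{-(1/2-s)d(e,g)}$.
\end{thmx}

Some restriction on $s$ is necessary when $G$ has property (T) (see Remark~\ref{Rem-T}). Theorem~\ref{ThmA} follows from a statement in which no group appears: Riesz kernels of small order are positive definite on every compact Ahlfors regular metric space (Theorem~\ref{Theo-Riesz}).

For the second question, we use an idea of Bekka and Kalantar \cite{BK}. They consider subgroups $H$ which act with a spectral gap on the complement of the base point in $G/H$. The gap puts a projection of finite rank into the $C^*$-algebra of $\la_{G/H}$. This produces a smallest ideal and turns weak equivalence into unitary equivalence. No subgroup is attached to $\pi_{d,s}$, but we show that sums over large balls of $G$ can take over the role of averages over $H$ (Theorem~\ref{Theo-Gap}).

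\begin{thmx}\label{ThmB}
Let $(d,s)$ be a unitary pair and $\pi=\pi_{d,s}$.
\begin{itemize}
\item[{\normalfont (i)}] The representation $\pi$ is irreducible and not tempered. The compact operators $\KK(\HH_{d,s})$ belong to $C^*_\pi(G)$ and form its smallest non-zero ideal.
\item[{\normalfont (ii)}] Assume that $s<s_0$ or, more generally, that $s<\ep$ with $\ep$ as in Definition~\ref{Def-Met}. Then there is an exact sequence
$$
0\to\KK(\HH_{d,s})\to C^*_\pi(G)\to\CRed(G/R)\to0,
$$
and $C^*_\pi(G)$ has exactly one non-trivial closed two-sided ideal.
\end{itemize}
\end{thmx}

For a free group with its standard metric, the gap can be read off from the construction of Pytlik and Szwarc \cite{PS}, whose representations are finite rank perturbations of the regular one.

Our next result shows that the geometry, which is lost at $s=0$, can be recovered from the weak equivalence class as soon as $s>0$.

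\begin{thmx}\label{ThmC}
Let $(d,s)$ and $(d',s')$ be unitary pairs. The following properties are equivalent:
\begin{itemize}
\item[{\normalfont (i)}] $\pi_{d,s}$ and $\pi_{d',s'}$ are weakly equivalent;
\item[{\normalfont (ii)}] $\pi_{d,s}$ and $\pi_{d',s'}$ are unitarily equivalent;
\item[{\normalfont (iii)}] $s=s'$ and $d-d'$ is bounded.
\end{itemize}
\end{thmx}

For lattices in $PSL_2(\RR)$, rigidity under unitary equivalence goes back to Bishop and Steger \cite{BSt}. Theorems~\ref{ThmA}, \ref{ThmB} and~\ref{ThmC} give at once the following corollary.

\begin{corx}\label{CorD}
Identify two metrics if their difference is bounded. Then $(d,s)\mapsto[\pi_{d,s}]$ is an \textbf{injective} map from the set of unitary pairs to $\Prim(G)$, and every $d\in\Met(G)$ occurs in an interval of such pairs.
\end{corx}

We finish with an application whose statement involves no metric. Property (T) gives a gap below $1$ in the spectrum of a Markov operator in the maximal $C^*$-algebra $C^*(G)$. For a hyperbolic group, there is never a gap immediately above the tempered spectrum.

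\begin{corx}\label{CorE}
Let $\mu$ be a symmetric probability measure on $G$ whose support is finite and generates $G$, and let $\rho=\|\la_G(\mu)\|$. There exists $\eta>0$ such that every $z\in(\rho,\rho+\eta)$ is an isolated eigenvalue of $\pi(\mu)$ for some irreducible unitary representation $\pi$. In particular, the spectrum of $\mu$ in $C^*(G)$ contains $[\rho,\rho+\eta]$.
\end{corx}

Section 2 contains the facts on $C^*$-algebras and hyperbolic groups that we need. Section 3 deals with Riesz kernels. In Section 4, we prove Theorem~\ref{ThmA} and study matrix coefficients. The spectral gap and Theorem~\ref{ThmB} are established in Section 5, Theorem~\ref{ThmC} in Section 6, and Corollary~\ref{CorE} in Section 7.

\section{Preliminaries}

The letters $C$ and $c$ denote positive constants which may change from line to line. We write $A\asymp B$ if $cA\le B\le CA$.

\subsection{Spectral gaps and compact operators}

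For a unitary representation $(\pi,\HH)$ of $G$, let $C^*_\pi(G)$ be the norm closure of $\pi(\CC[G])$. A representation $\pi'$ is \textbf{weakly contained} in $\pi$ if $\|\pi'(a)\|\le\|\pi(a)\|$ for all $a\in\CC[G]$, and \textbf{weakly equivalent} to $\pi$ if equality always holds. It is \textbf{tempered} if it is weakly contained in the regular representation $\la_G$. Ideals are closed and two-sided. We denote by $\|T\|_\ess$ the distance from an operator $T$ to the compact operators.

\begin{definition}
We say that $\pi$ has an \textbf{essential spectral gap} if $\|\pi(a)\|_\ess<\|\pi(a)\|$ for some self-adjoint $a\in\CC[G]$.
\end{definition}

If a subgroup $H$ has the spectral gap property of \cite{BK}, then $\la_{G/H}$ has such a gap, with $a$ a probability measure on $H$. The next lemma is the mechanism behind Theorems A and B of \cite{BK}.

\begin{lemma}\label{Lem-BK}
Let $(\pi,\HH)$ be irreducible with an essential spectral gap. Then $\KK(\HH)$ is the smallest non-zero ideal of $C^*_\pi(G)$. Every irreducible representation which is weakly equivalent to $\pi$ is unitarily equivalent to $\pi$.
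\end{lemma}

\begin{proof}
The spectral projection of $\pi(a)$ for the set $\{\pm\|\pi(a)\|\}$ is non-zero, has finite rank, and lies in $C^*_\pi(G)$. By \cite[Corollary 4.1.10]{Dix}, the image of an irreducible representation contains all compact operators once it contains a non-zero one, and such a representation is determined by its kernel. If $J$ is a non-zero ideal, then $J\KK(\HH)\ne\{0\}$. Since $\KK(\HH)$ is simple, it is contained in $J$.
\end{proof}

\subsection{Strongly hyperbolic metrics}

From now on, $G$ is a non-elementary hyperbolic group and $\oG=G\cup\bG$. For a left invariant pseudo-metric $d$ on $G$, we write
$$
|g|=d(e,g),\qquad (g|h)=\tfrac12\big(|g|+|h|-d(g,h)\big),\qquad B_n=\{g\in G: |g|\le n\}.
$$
We call $d$ \textbf{roughly geodesic} if, for some $C$, any $g,h\in G$ are the end points of a map $\gamma:[0,d(g,h)]\to G$ with $\big|d(\gamma(a),\gamma(b))-|a-b|\big|\le C$ for all $a,b$.

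\begin{definition}\label{Def-Met}
$\Met(G)$ is the set of left invariant, roughly geodesic pseudo-metrics $d$ on $G$ such that
\begin{itemize}
\item[(i)] the identity is a quasi-isometry between $d$ and a word metric;
\item[(ii)] $\limsup_n\frac1n\log\#B_n=1$;
\item[(iii)] $d$ is \textbf{strongly hyperbolic}: for some $\ep\in(0,1]$,
$$
e^{-\ep(x|y)}\le e^{-\ep(x|z)}+e^{-\ep(z|y)}\qquad\text{for all}\quad x,y,z\in G.
$$
\end{itemize}
\end{definition}

Condition (ii) is a normalization. Condition (iii) is due to Nica and \v Spakula \cite{NS}, who verified it for CAT($-1$) spaces and for Green metrics.

Let $d\in\Met(G)$. The Gromov product extends to a continuous map $\oG\times\oG\to[0,\infty]$, which is infinite exactly on the diagonal of $\bG$. Inequality (iii) persists on $\oG$, and
$$
\varrho(x,y)=e^{-\ep(x|y)}
$$
is a metric defining the topology of $\bG$ (see \cite{NS}). With $\delta=\ep^{-1}\log2$, we have $(x|y)\ge\min\{(x|z),(z|y)\}-\delta$. Set
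$$
P(g,x)=e^{2(g|x)-|g|}\qquad\text{for}\quad g\in G,\ x\in\bG.
$$
Then $e^{-|g|}\le P(g,\cdot)\le e^{|g|}$, and $P(g,\cdot)$ is Lipschitz for $\varrho$, by (iii). The definition of the Gromov product gives
\begin{equation}\label{Eq-Conf}
\begin{aligned}
2(g^{-1}x|g^{-1}y)&=2(x|y)-\log P(g,x)-\log P(g,y),\\
(g|gy)&=|g|-(g^{-1}|y).
\end{aligned}
\end{equation}

Let $\nu$ be the Hausdorff measure of $(\bG,\varrho)$ in dimension $1/\ep$. We will use the following known facts.
\begin{itemize}
\item[(H1)] The measure $\nu$ is finite and ergodic, and $\nu\{y:(x|y)\ge r\}\asymp e^{-r}$ for $x\in\bG$ and $r\ge0$. Moreover, $\#B_n\asymp e^n$ for $n\ge0$ (\cite{Coo}; see \cite[\S2]{BHM} for non-geodesic metrics). We normalize $\nu$ to have mass one.
\item[(H2)] The quasi-regular representation $\pi_{d,0}$ on $L^2(\bG,\nu)$ is tempered (\cite{Ada}, \cite{Kuh}).
\item[(H3)] There exists $N$ with $\|\la_G(a)\|\le C(1+n)^N\|a\|_2$ for every $a\in\CC[G]$ supported in $B_n$ (\cite{Har}).
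\item[(H4)] The subgroup $R$ acts trivially on $\bG$, and $\CRed(G/R)$ is simple (\cite{Har}, \cite{BKKO}).
\end{itemize}
By \eqref{Eq-Conf}, the map $g^{-1}$ is conformal for $\varrho$ with derivative $P(g,\cdot)^\ep$. Hence $dg_*\nu/d\nu=P(g,\cdot)$.

The upper bound in (H1) also holds for $x\in G$. Indeed, if $y_0\in\bG$ satisfies $(x|y_0)\ge r$, then $(x|y)\ge r$ implies $(y_0|y)\ge r-\delta$. Summing over the sets where $r+k\le(x|y)<r+k+1$, we obtain, for every $a<1$,
\begin{equation}\label{Eq-Int}
\int_{(x|y)\ge r}e^{a(x|y)}\,d\nu(y)\le C_a\,e^{-(1-a)r}\qquad\text{for all}\quad x\in\oG,\ r\ge0.
\end{equation}

\subsection{Counting elements in balls}

For an integer $n\ge1$, consider the measure
$$
\tau_n=e^{-n}\sum_{g\in B_n}\delta_{(g,g^{-1})}\qquad\text{on}\quad\oG\times\oG.
$$

\begin{lemma}\label{Lem-Count}
\begin{itemize}
\item[{\normalfont (i)}] We have $\#\{g\in B_n:(g|x)\ge a\}\le Ce^{n-a}$ for $x\in\oG$ and $a\ge0$.
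\item[{\normalfont (ii)}] Every weak* limit point $m$ of $(\tau_n)_n$ is a non-zero measure on $\bG\times\bG$, and $m\le C\,\nu\otimes\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x,y\in\oG$ and $a,b\ge0$. We claim that at most $Ce^{n-a-b}$ elements $g$ satisfy
$$
a+b\le|g|\le n,\qquad (g|x)\ge a,\qquad (g^{-1}|y)\ge b.
$$
Indeed, choose a rough geodesic $\gamma$ from $e$ to $g$, and write $g=uwv^{-1}$ with $u=\gamma(a)$ and $uw=\gamma(|g|-b)$. Then $w\in B_{n-a-b+C}$. We have $|u|\le a+C$ and $(u|g)\ge a-C$, and so $(u|x)\ge a-C-\delta$. Two elements with these bounds on $|u|$ and $(u|x)$ are at distance at most $4C+4\delta$. So the number of possible $u$ is bounded, and likewise for $v$. The claim follows from (H1).

Since $(g|x)\le|g|$, the case $b=0$ is Item (i).

The measure $m$ is non-zero by (H1), and it is carried by $\bG\times\bG$. The claim with $a=b$ shows that the open set $\{(p,q):(p|x)>a,\ (q|y)>a\}$ has $m$-measure at most $Ce^{-2a}$. So $m(B)\le C(\nu\otimes\nu)(B)$ for every ball $B$ of $\bG\times\bG$ with the maximum metric. As $\nu\otimes\nu$ is doubling, Vitali's covering lemma gives Item (ii).
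\end{proof}

\section{Riesz kernels on Ahlfors regular spaces}

In this section, $(Z,\varrho)$ is a compact metric space of diameter at most one. It carries a probability measure $\nu$ which is \textbf{Ahlfors regular} of dimension $D>0$:
$$
C_0^{-1}r^D\le\nu(B(x,r))\le C_0r^D\qquad\text{for all}\quad x\in Z,\ 0<r\le1.
$$
A dyadic decomposition gives, for $a>0$ and all $x\in Z$, $r>0$,
\begin{equation}\label{Eq-Dyadic}
\int_{\varrho(x,y)<r}\frac{d\nu(y)}{\varrho(x,y)^{D-a}}\le C_ar^a,
\qquad
\int_{\varrho(x,y)\ge r}\frac{d\nu(y)}{\varrho(x,y)^{D+a}}\le C_ar^{-a}.
\end{equation}
By Schur's test, the kernel $\varrho^{\alpha-D}$ defines a bounded operator $J_\alpha$ on $L^2(Z,\nu)$ for $0<\alpha<D$.

\begin{theorem}\label{Theo-Riesz}
There exists $\alpha_0\in(0,1/4]$, depending only on $D$ and $C_0$, such that $\langle J_\alpha f,f\rangle>0$ for $0<\alpha<\alpha_0$ and every non-zero $f\in L^2(Z,\nu)$.
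\end{theorem}

We will write $J_\alpha$ as an integral over scales, a familiar device for fractional integrals on metric spaces (see \cite{GSV}). The individual scales need not be positive operators. However, a function of a given frequency receives a positive contribution from all much finer scales. These contributions add up to a term of order $1/\alpha$, while the errors stay bounded.

\begin{proof}
If $D<1$, we replace $\varrho$ by the metric $\varrho^D$, which only reparametrizes the family of kernels. So we may assume that $D\ge1$. For $r>0$, let $K_r$ and $M_r$ be the integral operators with kernels
$$
k_r=r^{-D}\max\{1-\varrho/r,\,0\}\qquad\text{and}\qquad r^{-D}\Un_{\{\varrho<r\}}.
$$
Both have norm at most $\min\{C_0,r^{-D}\}$. A direct computation gives
\begin{equation}\label{Eq-Scales}
\varrho^{\alpha-D}=(D-\alpha)(D-\alpha+1)\int_0^\infty r^{\alpha-1}k_r\,dr.
\end{equation}
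Consider the quadratic form
$$
\EE(u)=\|u\|^2+\iint\frac{|u(x)-u(y)|^2}{\varrho(x,y)^{D+1}}\,d\nu(x)d\nu(y)
$$
on the space of $u\in L^2(Z,\nu)$ where it is finite. It is closed, by Fatou's lemma, and its domain contains the Lipschitz functions, by \eqref{Eq-Dyadic}. Hence $\EE(u)=\|L^{1/2}u\|^2$ for a self-adjoint operator $L\ge1$.

\step{1} There exists $C_1$ such that, for all $r>0$ and $v\in L^2(Z,\nu)$,
$$
\|K_rv\|\le C_1\|(rL)^{-1/2}v\|\qquad\text{and}\qquad
\langle K_rv,v\rangle\ge-C_1\langle(rL)^{-1/2}v,v\rangle.
$$

Indeed, let us estimate $\EE(K_rf)$ for $f\in L^2(Z,\nu)$. Since $D\ge1$, we have $\|K_rf\|^2\le C_0^2r^{-1}\|f\|^2$. By \eqref{Eq-Dyadic}, the pairs with $\varrho(x,y)\ge r$ contribute at most $Cr^{-1}\|K_rf\|^2\le Cr^{-1}\|f\|^2$ to the double integral. If $\varrho(x,y)<r$, then
$$
|k_r(x,z)-k_r(y,z)|\le r^{-D-1}\varrho(x,y)\,\Un_{\{\varrho(x,z)<2r\}},
$$
and so
$$
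|K_rf(x)-K_rf(y)|\le2^Dr^{-1}\varrho(x,y)\,(M_{2r}|f|)(x).
$$
By \eqref{Eq-Dyadic} again, these pairs also contribute at most $Cr^{-1}\|f\|^2$. Therefore $\|L^{1/2}K_r\|\le C_1r^{-1/2}$.

As $\langle K_rv,f\rangle=\langle L^{-1/2}v,L^{1/2}K_rf\rangle$, the first inequality follows. It says that $K_r^2\le C_1^2(rL)^{-1}$. Since the square root is operator monotone, we get $-K_r\le|K_r|\le C_1(rL)^{-1/2}$, which is the second inequality.

\step{2} Let $c_1=2^{-D-1}C_0^{-1}$. For $r\le1$ and $u$ in the domain of $\EE$, we have
$$
\langle K_ru,u\rangle\ge c_1\|u\|^2-r\EE(u).
$$

Indeed, by the symmetry of $k_r$,
$$
\langle K_ru,u\rangle=\int(K_r\Un)|u|^2d\nu-\frac12\iint k_r(x,y)|u(x)-u(y)|^2\,d\nu(x)d\nu(y).
$$
We have $K_r\Un(x)\ge\frac12r^{-D}\nu(B(x,r/2))\ge c_1$ and $k_r\le r\varrho^{-D-1}$.

\step{3} Let $C_2=C_1+2C_1^2/c_1$, and set
$$
\psi(\xi)=\frac{c_1}2-\xi\quad\text{for }0<\xi\le1,\qquad
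\psi(\xi)=-C_2\,\xi^{-1/2}\quad\text{for }\xi>1.
$$
Then $K_r\ge\psi(rL)$ for every $r>0$.

Indeed, write $f=u+v$ with $u=\Un_{(0,1]}(rL)f$. If $r>1$, then $u=0$, so the inequality of Step 2 holds for $u$ in all cases. Together with Step 1, it gives
\begin{align*}
\langle K_rf,f\rangle
&\ge\langle K_ru,u\rangle-\frac{c_1}2\|u\|^2-\frac2{c_1}\|K_rv\|^2+\langle K_rv,v\rangle\\
&\ge\frac{c_1}2\|u\|^2-\langle rLu,u\rangle-\frac{2C_1^2}{c_1}\langle(rL)^{-1}v,v\rangle-C_1\langle(rL)^{-1/2}v,v\rangle\\
&\ge\langle\psi(rL)f,f\rangle.
\end{align*}

\step{4} The theorem holds with $\alpha_0=\min\{1/4,\ c_1/(2+8C_2)\}$.

Indeed, let $0<\alpha<\alpha_0$. For $\xi\ge1$, we have
$$
\int_0^\infty r^{\alpha-1}\psi(r\xi)\,dr=A_\alpha\,\xi^{-\alpha},
\qquad
A_\alpha=\frac{c_1}{2\alpha}-\frac1{1+\alpha}-\frac{C_2}{1/2-\alpha}>0.
$$
The same integral with $|\psi|$ in place of $\psi$ is bounded uniformly in $\xi\ge1$. So \eqref{Eq-Scales}, Step 3, the spectral theorem and Fubini's theorem yield
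$$
J_\alpha\ge(D-\alpha)(D-\alpha+1)A_\alpha\,L^{-\alpha}.
$$
Since $L^{-\alpha}$ is positive and injective, the proof is complete.
\end{proof}

\section{The complementary series}

\subsection{Construction}

Let $d\in\Met(G)$ and $0<s<1/2$. Throughout the rest of the paper, we write
$$
t=\tfrac12-s,
$$
and $L^2$ stands for $L^2(\bG,\nu)$. For $z\in\RR$, the formula
$$
\sigma_z(g)f(x)=P(g,x)^{\frac12+z}f(g^{-1}x)
$$
defines a representation of $G$ by bounded operators on $L^2$ and on $C(\bG)$.

The operator $I_s$ has kernel $e^{2t(x|y)}$. By \eqref{Eq-Int}, it is bounded and self-adjoint on $L^2$. For bounded $f$, the integral $I_sf(x)$ makes sense for all $x\in\oG$, and $I_sf\in C(\oG)$. Indeed, \eqref{Eq-Int} shows that $I_sf$ is the uniform limit of the functions obtained from the continuous kernels $e^{2t\min\{(x|y),r\}}$. From \eqref{Eq-Conf} and a change of variables, we get
\begin{equation}\label{Eq-Inter}
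I_s\sigma_s(g)=\sigma_{-s}(g)I_s,\qquad
\langle\sigma_s(g)f,u\rangle=\langle f,\sigma_{-s}(g^{-1})u\rangle.
\end{equation}
Hence $\sigma_s$ preserves the form $\langle f,f'\rangle_s=\langle I_sf,f'\rangle$.

\begin{lemma}\label{Lem-Coef}
We have $\langle\sigma_s(g)\Un,\Un\rangle_s\asymp e^{-t|g|}$. For $f,f'\in C(\bG)$,
$$
e^{t|g|}\langle\sigma_s(g)f,f'\rangle_s-I_sf(g^{-1})\,\overline{I_sf'(g)}\longrightarrow0\qquad\text{as}\quad|g|\to\infty.
$$
\end{lemma}

\begin{proof}
By \eqref{Eq-Inter},
$$
e^{t|g|}\langle\sigma_s(g)f,f'\rangle_s=\int e^{2t(g^{-1}|y)}f(y)\,\overline{I_sf'(gy)}\,d\nu(y).
$$
Since $1\le I_s\Un\le C$ on $\oG$, the first assertion follows. For the second one, we have to replace $I_sf'(gy)$ by $I_sf'(g)$ in this integral. By \eqref{Eq-Int}, the points $y$ with $(g^{-1}|y)\ge|g|/2$ cause an error $O(e^{-s|g|})$. For the other points, $(g|gy)\ge|g|/2$ by \eqref{Eq-Conf}. So $I_sf'(gy)-I_sf'(g)$ tends to $0$ uniformly in these $y$, because $I_sf'$ is continuous on the compact space $\oG$.
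\end{proof}

When $(d,s)$ is unitary, $\HH_{d,s}$ is the Hausdorff completion of $L^2$ for $\langle\cdot,\cdot\rangle_s$, and $\pi_{d,s}$ is the extension of $\sigma_s$ to $\HH_{d,s}$.

\begin{proof}[Proof of Theorem~\ref{ThmA}]
By (H1), $(\bG,\varrho,\nu)$ is Ahlfors regular of dimension $D=1/\ep$. We have $I_s=J_\alpha$ for $\alpha=2s/\ep$. So Theorem~\ref{Theo-Riesz} applies for $s<s_0:=\ep\alpha_0/2$. The last assertion is contained in Lemma~\ref{Lem-Coef}.
\end{proof}

Observe that $s_0<\ep$.

\begin{remark}\label{Rem-T}
\begin{itemize}
\item[(i)] By Lemma~\ref{Lem-Coef}, the matrix coefficients of $\pi_{d,s}$ vanish at infinity. So $\HH_{d,s}$ is infinite dimensional and has no non-zero invariant vector. On the other hand, $\langle\sigma_s(g)\Un,\Un\rangle_s\to1$ as $s\to1/2$, for every $g$. Hence, if $G$ has property (T), then $(d,s)$ is not unitary for $s$ close to $1/2$.
\item[(ii)] We do not determine the exact set of unitary parameters. Nor do we treat word metrics, which need not be strongly hyperbolic.
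\end{itemize}
\end{remark}

\subsection{Averages of matrix coefficients}

Until the end of Section 5, we fix a unitary pair $(d,s)$ and write $(\pi,\HH)$ for $(\pi_{d,s},\HH_{d,s})$. The image of $C(\bG)$ is dense in $\HH$. Since $\|I_sf\|_2^2\le\|I_s\|\langle f,f\rangle_s$, the operator $I_s$ extends to a bounded map
$$
I_s:\HH\to L^2,
$$
which intertwines $\pi$ and $\sigma_{-s}$. This map is injective, because $\langle v,f\rangle_s=\langle I_sv,f\rangle$ for $v\in\HH$ and $f\in L^2$.

The next lemma transfers estimates from function spaces to $\HH$. It is the usual argument for symmetrizable operators (see \cite{Lax}).

\begin{lemma}\label{Lem-Transfer}
Let $a\in\CC[G]$ be self-adjoint, $f\in C(\bG)$ and $\theta>0$. Assume that $\|\sigma_{-s}(a)^kI_sf\|_2=O(\theta^k)$. Then the spectral measure of $\pi(a)$ at $f$ is supported in $[-\theta,\theta]$. In particular, $\|\pi(a)\|$ is at most the norm of $\sigma_{-s}(a)$ on $C(\bG)$.
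\end{lemma}

\begin{proof}
The moment of order $2k$ of this measure is $\langle\sigma_{-s}(a)^{2k}I_sf,f\rangle$, which is $O(\theta^{2k})$.
\end{proof}

The proof of the following proposition uses the averaging method of \cite{BM}, \cite{Gar} and \cite{BP}, in a form which needs no equidistribution theorem.

\begin{proposition}\label{Pro-Average}
For all non-zero $v,w\in\HH$, we have
$$
\limsup_n\ e^{-n}\sum_{g\in B_n}e^{t|g|}\,|\langle\pi(g)v,w\rangle_s|>0.
$$
In particular, $\pi$ is irreducible.
\end{proposition}

\begin{proof}
Choose a subsequence $(\tau_{n_k})_k$ converging to a measure $m$. For $\Phi\in C(\oG\times\oG)$, set
$$
b_n=e^{-n}\sum_{g\in B_n}\Phi(g,g^{-1})\,e^{t|g|}\,g\ \in\CC[G].
$$

\step{1} The operators $\pi(b_n)$ are uniformly bounded.

Indeed, $e^{t|g|}P(g,x)^t=e^{2t(g|x)}$. So the norms of $\sigma_{-s}(b_n)$ and $\sigma_{-s}(b_n^*)$ on $C(\bG)$ are at most
$$
\|\Phi\|_\infty\sup_xe^{-n}\sum_{g\in B_n}e^{2t(g|x)}\le C\|\Phi\|_\infty\sum_{j\ge0}e^{(2t-1)j}<\infty,
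$$
by Lemma~\ref{Lem-Count}.i. Now apply Lemma~\ref{Lem-Transfer} to $b_n^*b_n$.

\step{2} For all $v,w\in\HH$,
$$
\lim_k\langle\pi(b_{n_k})v,w\rangle_s=\int\Phi(x,y)\,I_sv(y)\,\overline{I_sw(x)}\,dm(x,y).
$$

Indeed, this holds for $v,w\in C(\bG)$, by Lemma~\ref{Lem-Coef}. The right-hand side is a bounded form on $\HH$, since $m\le C\nu\otimes\nu$. The general case follows by density and Step 1.

\step{3} We prove the proposition.

Assume that the upper limit is zero for some non-zero $v,w$. Then it is also zero for $\pi(g)v$ and $\pi(h)w$, for all $g,h\in G$. As $\Phi$ is arbitrary, Step 2 shows that
$$
(\sigma_{-s}(g)I_sv)(y)\cdot\overline{(\sigma_{-s}(h)I_sw)(x)}=0\qquad\text{for $m$-almost all }(x,y).
$$
The sets $\{I_sv\ne0\}$ and $\{I_sw\ne0\}$ have positive measure. By ergodicity, the translates of each of them cover $\bG$ up to a null set. So $m$ is carried by a $\nu\otimes\nu$-null set, and this contradicts Lemma~\ref{Lem-Count}.ii.

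Finally, no matrix coefficient of two non-zero vectors vanishes identically, and so $\pi$ is irreducible.
\end{proof}

\section{\texorpdfstring{$C^*$}{C*}-algebras associated to the complementary series}

\subsection{Sobolev spaces on the boundary}

Fix $\beta$ with $0<\beta\le s$ and $\beta<\ep$. Consider the measure
$$
dm_\beta(x,y)=e^{(1+2\beta)(x|y)}\,d\nu(x)d\nu(y)
$$
on $\bG\times\bG$, and write $\nabla u(x,y)=u(x)-u(y)$. Let $W$ be the Hilbert space of all $u\in L^2$ with
$$
\|u\|_W^2:=\|u\|_2^2+\|\nabla u\|_{L^2(m_\beta)}^2<\infty.
$$
Spaces of this kind are also used in \cite{BSp}.

\begin{lemma}\label{Lem-Sobolev}
\begin{itemize}
\item[{\normalfont (i)}] The inclusion $W\to L^2$ is compact.
\item[{\normalfont (ii)}] We have $I_sf\in W$ for every $f\in C(\bG)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $A_ru(x)$ be the mean of $u$ over $\{y:(x|y)\ge r\}$. The operator $A_r$ has a bounded kernel and so is compact on $L^2$. By Jensen's inequality and (H1),
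$$
\|u-A_ru\|_2^2\le Ce^r\iint_{(x|y)\ge r}|\nabla u|^2\,d\nu\,d\nu\le Ce^{-2\beta r}\|u\|_W^2.
$$
So the inclusion is a norm limit of compact operators.

\noindent
(ii) Choose $\gamma$ with $\beta<\gamma<\min\{\ep,2s\}$. For $0<p\le q$, $a>0$ and $0<\theta<1$, we have
$$
p^{-a}-q^{-a}\le p^{-a}\min\{1,\ a(q-p)/p\}\le a^\theta p^{-a-\theta}(q-p)^\theta.
$$
Take $a=2t/\ep$, $\theta=\gamma/\ep$ and $\{p,q\}=\{\varrho(x,z),\varrho(y,z)\}$. This gives
$$
|e^{2t(x|z)}-e^{2t(y|z)}|\le Ce^{-\gamma(x|y)}\big(e^{(2t+\gamma)(x|z)}+e^{(2t+\gamma)(y|z)}\big).
$$
Since $2t+\gamma<1$, it follows from \eqref{Eq-Int} that $|\nabla I_sf(x,y)|\le C\|f\|_\infty e^{-\gamma(x|y)}$. This function is in $L^2(m_\beta)$, because $1+2\beta-2\gamma<1$.
\end{proof}

\subsection{The spectral gap}

\begin{theorem}\label{Theo-Gap}
Let $a_n=\sum_{g\in B_n}g\in\CC[G]$.
\begin{itemize}
\item[{\normalfont (i)}] We have
$$
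\|\pi(a_n)\|\ge c\,e^{(\frac12+s)n}\qquad\text{and}\qquad
\|\pi(a_n)\|_\ess\le C(1+n)^Ne^{(\frac12+s-\beta)n}.
$$
In particular, $\pi$ has an essential spectral gap.
\item[{\normalfont (ii)}] If $s<\ep$, then $\|\pi(b)\|_\ess\le\|\la_G(b)\|$ for every $b\in\CC[G]$.
\end{itemize}
\end{theorem}

\begin{proof}
Write $P_2(g)(x,y)=P(g,x)P(g,y)$. By \eqref{Eq-Conf}, we have $g_*m_\beta=P_2(g)^{1/2-\beta}m_\beta$. So
$$
\kappa(g)\Psi(x,y)=P_2(g)(x,y)^{\frac14-\frac\beta2}\,\Psi(g^{-1}x,g^{-1}y)
$$
defines a unitary representation on $L^2(m_\beta)$. As $m_\beta$ is equivalent to $\nu\otimes\nu$, the representation $\kappa$ is equivalent to $\pi_{d,0}\otimes\pi_{d,0}$. It is therefore tempered, by (H2) and Fell's absorption principle. Set
$$
V(g)=P_2(g)^{\frac{\beta-s}2}\kappa(g)\qquad\text{for}\quad g\in G,
$$
and extend $V$ linearly to $\CC[G]$.

\step{1} For $a\in\CC[G]$, the operator $\sigma_{-s}(a)$ is bounded on $W$, with essential norm at most $\|V(a)\|$.

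Indeed, let $g\in G$ and $p=P(g,\cdot)^t$. For $u\in W$,
\begin{align*}
\nabla\sigma_{-s}(g)u(x,y)&=p(x)u(g^{-1}x)-p(y)u(g^{-1}y),\\
V(g)\nabla u(x,y)&=\sqrt{p(x)p(y)}\,\big(u(g^{-1}x)-u(g^{-1}y)\big).
\end{align*}
Since $p$ is Lipschitz and bounded away from zero, the difference of these two functions is bounded by
$$
C_g\,e^{-\ep(x|y)}\big(|u(g^{-1}x)|+|u(g^{-1}y)|\big).
$$
As $\beta<\ep$, its norm in $L^2(m_\beta)$ is at most $C_g\|u\|_2$, by \eqref{Eq-Int}. Summing over $g$, we obtain an inequality of Doeblin--Fortet type:
$$
\|\sigma_{-s}(a)u\|_W\le\|V(a)\|\,\|u\|_W+C_a\|u\|_2.
$$
Let $\eta>0$. By Lemma~\ref{Lem-Sobolev}.i, we have $\|u\|_2\le\eta\|u\|_W$ on a closed subspace of finite codimension in $W$. So the essential norm is at most $\|V(a)\|+C_a\eta$, and the claim follows.

\step{2} For self-adjoint $a\in\CC[G]$, we have $\|\pi(a)\|_\ess\le\|V(a)\|$.

Indeed, let $\theta>\|V(a)\|$. By Step 1, the part of the spectrum of $\sigma_{-s}(a)|_W$ which lies in $\{|z|\ge\theta\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. So $W$ has a closed invariant subspace $W_0$ of finite codimension on which the spectral radius is less than $\theta$. By Lemma~\ref{Lem-Sobolev}.ii, the space
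$$
\{f\in C(\bG): I_sf\in W_0\}
$$
has finite codimension in $C(\bG)$. By Lemma~\ref{Lem-Transfer}, it is annihilated by the spectral projection of $\pi(a)$ for $\RR\setminus[-\theta,\theta]$. Since $C(\bG)$ has dense image in $\HH$, this projection has finite rank. Hence $\|\pi(a)\|_\ess\le\theta$.

\step{3} We prove Items (i) and (ii).

If $s<\ep$, we may take $\beta=s$. Then $V=\kappa$ is tempered, and Item (ii) follows from Step 2 applied to $b^*b$.

In general, $P_2(g)^{(\beta-s)/2}\le e^{(s-\beta)|g|}$. So $|V(a_n)\Psi|\le e^{(s-\beta)n}\kappa(a_n)|\Psi|$ pointwise. By Step 2, (H3) and (H1),
$$
\|\pi(a_n)\|_\ess\le e^{(s-\beta)n}\|\la_G(a_n)\|\le C(1+n)^Ne^{(\frac12+s-\beta)n}.
$$
Finally, Lemma~\ref{Lem-Coef} gives $\langle\pi(a_n)\Un,\Un\rangle_s\ge c\,e^{-tn}\,\#B_n\ge c\,e^{(\frac12+s)n}$.
\end{proof}

\subsection{The ideal structure}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
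(i) The representation $\pi$ is irreducible, by Proposition~\ref{Pro-Average}. The lower bound in Theorem~\ref{Theo-Gap}.i and (H3) show that it is not tempered. The remaining assertions follow from Theorem~\ref{Theo-Gap}.i and Lemma~\ref{Lem-BK}.

\noindent
(ii) The algebra $C^*_\pi(G)/\KK(\HH)$ is non-zero, since $\HH$ is infinite dimensional. By Theorem~\ref{Theo-Gap}.ii, it is a quotient of $\CRed(G)$. As $R$ acts trivially on $\bG$, the representation $\pi$ is trivial on $R$. So the quotient map factors through $p_R\CRed(G)\cong\CRed(G/R)$, where $p_R$ is the central projection given by averaging over $R$. This algebra is simple by (H4), and the exact sequence follows. Every non-zero ideal of $C^*_\pi(G)$ contains $\KK(\HH)$, and hence equals $\KK(\HH)$ or $C^*_\pi(G)$.
\end{proof}

\section{Rigidity of the complementary series}

Let $d,d'\in\Met(G)$. The objects attached to $d'$ carry a prime.

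\subsection{Comparing two metrics}

The following lemma is essentially known (see \cite{Fur}, \cite{BHM}, \cite{Gar}). We prove it in the form we need.

\begin{lemma}\label{Lem-TwoMetrics}
\begin{itemize}
\item[{\normalfont (i)}] If $\nu$ and $\nu'$ are not mutually singular, then $d-d'$ is bounded.
\item[{\normalfont (ii)}] If $d-d'$ is bounded, then $\nu'=e^u\nu$ for some $u\in C(\bG)$, and
$$
\Theta(x,y):=2(x|y)'-2(x|y)+u(x)+u(y)
$$
is constant on pairs of distinct points.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\omega=\log P'-\log P$.

\noindent
(i) Both measures are quasi-invariant and ergodic, so they are equivalent. The function $u=\log(d\nu'/d\nu)$ satisfies, almost everywhere,
\begin{equation}\label{Eq-Cobound}
\omega(g,x)=u(g^{-1}x)-u(x).
\end{equation}
Let $E$ be a set of positive measure on which $u$ is bounded, and let $x$ be a density point of $E$ for $\nu$. Using rough geodesics, choose $g_k\in G$ with $|g_k|\to\infty$ and $(g_k|x)\ge|g_k|-C$. We may assume that $g_k^{-1}$ converges to some $z\in\bG$.

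Let $U\subset\bG$ be a non-empty open set with $z\notin\overline U$. The products $(g_k^{-1}|y)$ and $(g_k^{-1}|y)'$ are bounded, uniformly in $k$ and in $y\in U$. So $P(g_k^{-1},\cdot)\asymp e^{-|g_k|}$ and $P'(g_k^{-1},\cdot)\asymp e^{-|g_k|'}$ on $U$. By \eqref{Eq-Conf}, the set $g_kU$ lies in a ball $D_k=\{y:(x|y)\ge|g_k|-C\}$. Hence
$$
\nu(U\setminus g_k^{-1}E)\le Ce^{|g_k|}\,\nu(D_k\setminus E)\longrightarrow0.
$$
By \eqref{Eq-Cobound}, we have $u=|g_k|'-|g_k|+O(1)$ on $U\cap g_k^{-1}E$. So the oscillation of $u$ on these sets is uniformly bounded, and $u$ is essentially bounded on $U$.

Finitely many translates of $U$ cover $\bG$. Thus $u$ is essentially bounded, and the continuous function $\omega$ is bounded on $G\times\bG$. Now fix distinct points $y_1,y_2\in\bG$. Since $\min_i(g|y_i)\le(y_1|y_2)+\delta$, we have $\min_y\log P(g,y)=-|g|+O(1)$, and likewise for $d'$. Therefore $|g|-|g|'$ is bounded.

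\noindent
(ii) Now the cocycle $\omega$ is bounded, and we use the argument of Gottschalk and Hedlund. The function $u=-\sup_g\omega(g,\cdot)$ satisfies \eqref{Eq-Cobound} everywhere. It is bounded and semi-continuous, so it has a point of continuity. For $\eta>0$, the set of points where its oscillation is at least $\eta$ is therefore a proper closed invariant subset of $\bG$. By minimality, this set is empty. So $u$ is continuous.

By (H1) and Vitali's covering lemma, $\nu$ and $\nu'$ are equivalent. The measures $e^u\nu$ and $\nu'$ have the same Radon--Nikodym cocycle, so they are proportional by ergodicity. After adding a constant to $u$, we have $\nu'=e^u\nu$.

By \eqref{Eq-Conf} and \eqref{Eq-Cobound}, the continuous symmetric function $\Theta$ is $G$-invariant. Let $g$ have infinite order, with repelling and attracting points $g^-$ and $g^+$. For $y\ne g^-$, we get
$$
\Theta(g^-,y)=\lim_n\Theta(g^-,g^ny)=\Theta(g^-,g^+).
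$$
The points $g^-$ are dense in $\bG$. So $\Theta$ does not depend on its second variable, and it is constant by symmetry.
\end{proof}

\subsection{Weak equivalence classes}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
By Theorem~\ref{Theo-Gap} and Lemma~\ref{Lem-BK}, Items (i) and (ii) are equivalent.

Assume (iii), and let $u$ be as in Lemma~\ref{Lem-TwoMetrics}.ii. By \eqref{Eq-Cobound}, the map $Uf=e^{-(1/2+s)u}f$ intertwines $\sigma_s$ and $\sigma_s'$. Moreover,
$$
\langle Uf,Uf\rangle_s'=\iint e^{t(2(x|y)'+u(x)+u(y))}f(y)\overline{f(x)}\,d\nu(x)d\nu(y)=e^{t\Theta}\langle f,f\rangle_s.
$$
So a multiple of $U$ extends to a unitary equivalence, and (ii) holds.

Assume now (ii), and let $t'=1/2-s'$. By Lemma~\ref{Lem-Coef}, the representation $\pi_{d,s}$ has a matrix coefficient comparable to $e^{-t'|g|'}$. By Proposition~\ref{Pro-Average}, there exists $c_0>0$ such that
\begin{equation}\label{Eq-Lower}
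\sum_{g\in B_n}e^{-t'|g|'}\ge c_0\,e^{(1-t)n}\qquad\text{for infinitely many }n.
\end{equation}
On the other hand, (H1) gives, for all $r\ge0$,
\begin{equation}\label{Eq-Upper}
\sum_{|g|'\le n-r}e^{-t'|g|'}\le Ce^{(1-t')(n-r)},\qquad
\sum_{\substack{g\in B_n\\|g|'>n+r}}e^{-t'|g|'}\le Ce^{(1-t')n-t'r}.
\end{equation}
Taking $r=0$, we find that $t'\le t$. By symmetry $t=t'$, that is, $s=s'$.

Next, fix an integer $r$ so large that both sums in \eqref{Eq-Upper} are at most $\frac{c_0}3e^{(1-t)n}$. For $n$ as in \eqref{Eq-Lower}, the elements $g\in B_n$ with $n-r<|g|'\le n+r$ contribute at least $\frac{c_0}3e^{(1-t)n}$ to the sum there. Each of them contributes at most $e^{-t(n-r)}$. Hence
$$
\#(B_n\cap B'_{n+r})\ge c\,e^n\qquad\text{for infinitely many }n.
$$
So the measures $e^{-n}\sum_{g\in B_n\cap B'_{n+r}}\delta_g$ have a non-zero limit point. By Lemma~\ref{Lem-Count}.ii, applied to $d$ and to $d'$, this limit is dominated by a multiple of $\nu$ and by a multiple of $\nu'$. Thus $\nu$ and $\nu'$ are not mutually singular, and $d-d'$ is bounded by Lemma~\ref{Lem-TwoMetrics}.i.
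\end{proof}

\begin{example}
Let $G$ be the fundamental group of a closed orientable surface of genus at least two. A point of its Teichm\"uller space $\mathcal T$ gives an orbit metric $d\in\Met(G)$, with $\ep=1$. Here $(d,s)$ is unitary for all $0<s<1/2$, and $\pi_{d,s}$ is the restriction to $G$ of a complementary series representation of $PSL_2(\RR)$. Metrics with bounded difference have the same marked length spectrum. So Corollary~\ref{CorD} gives an injection
$$
\mathcal T\times(0,1/2)\to\Prim(G).
$$
By Theorem~\ref{ThmB}, the closure of a point in the image consists of that point and the class of $\la_G$.
\end{example}

\section{Spectra of Markov operators}

Let $\mu$ and $\rho$ be as in Corollary~\ref{CorE}, and let $\ell$ be a word length on $G$.

\subsection{The Green metric at the spectral radius}

For $z\ge\rho$, set
$$
\GG_z(g)=\sum_{n\ge0}z^{-n}\mu^{*n}(g),\qquad F_z(g)=\GG_z(g)/\GG_z(e),\qquad F=F_\rho.
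$$
Since $G$ is non-amenable, the series converges also for $z=\rho$. The function $F_z$ is the first passage generating function, and $F_z(gh)\ge F_z(g)F_z(h)$ (see \cite[\S1 and \S7]{Woe}). As $F$ is symmetric and $F(e)=1$,
$$
d_\mu(g,h)=-2\log F(g^{-1}h)
$$
is a left invariant pseudo-metric.

Any four points of $G$ can be labelled $x,x',y,y'$ so that the word geodesics between them follow, up to a uniformly bounded distance, a tree in which a segment $[p,q]$ separates $\{x,x'\}$ from $\{y,y'\}$. We need the following results of Gou\"ezel \cite[\S\S2--3]{Gou}. The first two are the Ancona inequalities and the strong Ancona inequalities at the spectral radius.
\begin{itemize}
\item[(G1)] If $y$ lies within word distance $r$ of a word geodesic from $x$ to $z$, then $d_\mu(x,y)+d_\mu(y,z)\le d_\mu(x,z)+C_r$.
\item[(G2)] For four points labelled as above,
$$
|d_\mu(x,y)+d_\mu(x',y')-d_\mu(x,y')-d_\mu(x',y)|\le Ce^{-c\,\ell(p^{-1}q)}.
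$$
\item[(G3)] The sums $\sum_{\ell(g)=n}F(g)^2$ are bounded, and $\sum_{g\in G}F(g)^2=\infty$.
\end{itemize}

The next lemma follows the treatment of the ordinary Green metric in \cite{NS}.

\begin{lemma}\label{Lem-Green}
We have $d_\mu\in\Met(G)$.
\end{lemma}

\begin{proof}
The product $F(g)\GG_\rho(g^{-1})$ is the contribution to $\GG_\rho(e)$ of the loops which visit $g$. These loops have length at least $c\,\ell(g)$, so $F(g)\to0$ as $\ell(g)\to\infty$. Cutting a geodesic into long pieces and using (G1), we get $d_\mu(e,g)\ge c\,\ell(g)-C$. The bound $d_\mu(e,g)\le C\ell(g)$ follows from the triangle inequality. So $d_\mu$ is quasi-isometric to the word metric. By (G1), word geodesics become rough geodesics for $d_\mu$ after reparametrization.

Since $F$ decays exponentially, (G3) shows that $\sum_gF(g)^{2a}$ converges exactly when $a>1$. So the growth rate is one.

Given four points, let $S_1\ge S_2\ge S_3$ be the three sums of two $d_\mu$-distances obtained by pairing the points. By (G1), the two sums compared in (G2) exceed the third one by $2d_\mu(p,q)+O(1)$. If $\ell(p^{-1}q)$ is large, they are therefore $S_1$ and $S_2$; otherwise, $S_1-S_3$ is bounded. In both cases,
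$$
S_1-S_2\le Ce^{-c(S_1-S_3)}
$$
for suitable constants. For $\ep\le\min\{1,2/C,2c\}$, it follows that
$$
1-e^{-\ep(S_1-S_2)/2}\le\tfrac\ep2(S_1-S_2)\le e^{-\ep(S_1-S_3)/2}.
$$
That is, $e^{\ep S_1/2}\le e^{\ep S_2/2}+e^{\ep S_3/2}$. For the points $e,x,y,z$, this gives condition (iii) of Definition~\ref{Def-Met}.
\end{proof}

\subsection{Eigenvalues above the tempered spectrum}

\begin{proof}[Proof of Corollary~\ref{CorE}]
For real $s<1/2$, set
$$
u_n(s)=\sum_{g\in G}\mu^{*n}(g)F(g)^{1-2s}\qquad\text{and}\qquad\Lambda(s)=\lim_nu_n(s)^{1/n}.
$$
The limit exists in $(0,1]$, because $u_n(s)$ is supermultiplicative in $n$ and at most one. By H\"older's inequality, $\log\Lambda$ is convex. So $\Lambda$ is continuous on $(-\infty,1/2)$.

\step{1} We have $\Lambda(0)\le\rho$, and $\Lambda(s)>\rho$ for $0<s<1/2$.

Indeed, $u_n(0)\GG_\rho(e)=\sum_k\rho^{-k}\mu^{*(n+k)}(e)\le\rho^n\GG_\rho(e)$, which gives the first inequality.

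Let $s>0$ and let $\ell_0$ be a positive integer. For $z>\rho$ close to $\rho$, we have $F_z\ge F/2$ on the elements of word length at most $\ell_0$. Cut a geodesic word for $g$ into $k=\lceil\ell(g)/\ell_0\rceil$ pieces $g_1,\dots,g_k$ of length at most $\ell_0$. By (G1),
$$
F_z(g)\ge\prod_iF_z(g_i)\ge2^{-k}\prod_iF(g_i)\ge C^{-k}F(g),
$$
where $C$ does not depend on $\ell_0$. As $F$ decays exponentially, we can choose $\ell_0$, and then $z>\rho$, such that $F_z\ge cF^{1+2s}$ on $G$. By (G3),
$$
\sum_nz^{-n}u_n(s)=\sum_g\GG_z(g)F(g)^{1-2s}\ge c\sum_gF(g)^2=\infty.
$$
Hence $\Lambda(s)\ge z>\rho$.

\step{2} Let $s_0$ be given by Theorem~\ref{ThmA} for $d_\mu$, let $0<s<s_0$, and let $\pi=\pi_{d_\mu,s}$. Then $\Lambda(s)$ is an isolated eigenvalue of $\pi(\mu)$.

Indeed, by Lemma~\ref{Lem-Coef}, the moments of the spectral measure of $\pi(\mu)$ at $\Un$ are comparable to $u_n(s)$. So the largest absolute value of a point in its support is $\Lambda(s)$. As the odd moments are positive, $\Lambda(s)$ itself belongs to the support. By Theorem~\ref{Theo-Gap}.ii and Step 1,
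$$
\|\pi(\mu)\|_\ess\le\rho<\Lambda(s),
$$
and the claim follows.

\medskip
By Step 1 and continuity, $\Lambda((0,s_0))$ contains an interval $(\rho,\rho+\eta)$. The representations in Step 2 are irreducible, and the spectrum of $\mu$ in $C^*(G)$ is closed. This proves the corollary.
\end{proof}

\end{document}
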